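\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\1{{\bf 1}}
\def\l{\lambda}
\def\La{\Lambda}
\def\Res{{\rm Res}}
\def\ord{{\rm ord}}
\def\<{\langle}
\def\>{\rangle}
\def\pf{\noindent{\bf Proof: \,}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}
{\Large\bf The Spectrum Condition and the Classification of\\[2mm]
Vertex Operator Algebras with $c=1$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a simple self-dual vertex operator algebra of CFT type with $c=1$, other than $L(1,0)$, contains a primary vector whose weight is a positive perfect square. This establishes the spectrum condition conjectured by F.~Xu. It follows that the known examples exhaust the simple vertex operator algebras with $c=1$ which are sums of highest weight Virasoro modules, and also the conformal nets with $c=1$. In particular, the Dong--Jiang characterization of $L(\frac12,0)\otimes L(\frac12,0)$ holds without rationality, $C_2$-cofiniteness or any condition on the effective central charge. 2020MSC: 17B69, 17B68, 81T05
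\end{abstract}

\section{Introduction}

Dong and Jiang \cite{DJ1}, extending \cite{ZD}, proved that $V\cong L(\frac12,0)\otimes L(\frac12,0)$ whenever $V$ is a simple, rational, $C_2$-cofinite vertex operator algebra with $c=\tilde c=1$, $V_1=0$ and $\dim V_2\geq2$ which is a sum of highest weight modules for the Virasoro algebra. Here we keep only simplicity, $c=1$ and the last hypothesis, and we determine all such $V$. They are $L(1,0)$, $M(1)$, $M(1)^+$, the rank one lattice algebras $V_L$, their orbifolds $V_L^+$, and the three exceptional orbifolds of the $A_1$ lattice algebra (Theorem \ref{mt}).

The theorem of \cite{DJ1} was a step in the classification of rational vertex operator algebras with $c=1$. That program was continued in \cite{DJ2}, \cite{DJ3} and has recently been completed by Gannon and Rayhaun \cite{GR}, by Carpi, Gaudio and Giorgetti \cite{CGG} and by S.~Xu \cite{XS1}, \cite{XS2}. The result of \cite{XS2} covers every strongly rational vertex operator algebra with $c=\tilde c=1$, with no hypothesis on its Virasoro module structure.

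Without rationality, the classification has been conditional. F.~Xu \cite{XF} (see also \cite{C}) classified the conformal nets with $c=1$ which satisfy the {\em spectrum condition}: either the net is the Virasoro net, or its vacuum representation contains $L(1,n^2)$ for some integer $n\geq1$. He conjectured that this condition always holds. The corresponding classification of vertex operator algebras is the work of Carpi, Gaudio and Giorgetti \cite{CGG}, which is the closest to ours. They deduce the spectrum condition for strongly rational algebras from the modularity of characters, and they note that the conjecture for nets was open even in the completely rational case. Our contribution is a proof of the spectrum condition in general (Theorem \ref{spec}). It uses no unitarity, modularity or growth assumption. The classification then follows from \cite{CGG} for vertex operator algebras, and from \cite{XF}, \cite{HT1}, \cite{HT2} for nets.

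The proof is arithmetic. If the spectrum condition fails, there is a primary vector whose weight $h$ is not a square and whose four-point function is a sum of conformal blocks in which no positive square weight occurs. The four-point function is rational, so its Taylor coefficients have essentially bounded denominators. The blocks, however, have poles at the zeros of the Kac determinant, and these poles produce denominators. Let $p$ be a large prime modulo which $h$ is not a square. We first show that the block of weight $p+1$ must occur. Using a second prime, we then show that this forces a block of square weight to occur. The basic tool is Al.~Zamolodchikov's residue formula for conformal blocks \cite{Z1}, \cite{Z2}, whose ingredients were proved by Feigin and Fuchs \cite{FF} and by Yanagida \cite{Y}.

Section 2 fixes notation and states the results quoted from the literature on $c=1$. In Section 3 we invert the expansion in conformal blocks and find the poles of the inverse. Section 4 contains the $p$-adic estimates, which are the heart of the paper. The main theorem and its consequences are proved in Section 5.

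\section{Preliminaries}

Let $V=\bigoplus_{n\in\Z}V_n$ be a vertex operator algebra \cite{FHL}, so that $\dim V_n<\infty$ and $V_n=0$ for $n\ll0$. It is of {\em CFT type} if $V_n=0$ for $n<0$ and $V_0=\C\1$. It is {\em self-dual} if it has a non-degenerate invariant bilinear form. By \cite{L}, invariant bilinear forms are symmetric, and they correspond to the linear functionals $(\1,\cdot)$ on $V_0/L(1)V_1$. The adjoint of $L(n)$ is $L(-n)$. A homogeneous vector is {\em primary} if it is killed by $L(n)$ for all $n>0$.

We write $V(c,k)$ for the Verma module of the Virasoro algebra and $L(c,k)$ for its irreducible quotient. An integer is a {\em square} if it equals $n^2$ with $n\in\Z$, and a {\em nonsquare} otherwise. The following facts can be found in \cite{KR}, \cite{FF}.

\begin{prop}\label{vir}
If $k$ is a nonsquare then $V(1,k)$ is irreducible. Every irreducible subquotient of $V(1,n^2)$ has square highest weight. The quotient of $V(1,0)$ by the submodule generated by its weight one space is $L(1,0)$.
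\end{prop}

Let $M(1)$ be the rank one Heisenberg vertex operator algebra and let $L_{2n}=\Z\alpha$ with $(\alpha,\alpha)=2n$. A superscript $+$ denotes the fixed points of the usual lift of $-1$. The known simple vertex operator algebras with $c=1$ which are unitary are
\begin{equation}\label{list}
L(1,0),\quad M(1),\quad M(1)^+,\quad V_{L_{2n}},\quad V_{L_{2n}}^+\ \ (n\geq1),\quad V_{L_2}^{A_4},\quad V_{L_2}^{S_4},\quad V_{L_2}^{A_5}.
\end{equation}

\begin{theorem}\label{cgg}
Let $V$ be a simple vertex operator algebra of CFT type with $c=1$ which is a direct sum of Virasoro modules $L(1,k)$. If $V=L(1,0)$, or if $V$ contains $L(1,n^2)$ for some integer $n\geq1$, then $V$ is isomorphic to a member of (\ref{list}).
\end{theorem}

This is Theorem 1.3 of \cite{CGG}. It is stated there under the assumption that $V_{L_2}^{A_5}$ is strongly rational, which is proved in \cite{XS1} and also follows from \cite{R}.

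\section{Conformal blocks and their inversion}

In Sections 3 and 4, $h$ is a fixed positive nonsquare integer. We deform the central charge. Let $K=\Q(t)$ and $c=13-6t-6t^{-1}$, so that $c=1$ at $t=1$. Put
$$\<k,l\>=kt-l,\qquad h_{r,s}=\frac{\<r,s\>^2-(t-1)^2}{4t}.$$
The letters $r,s$ will always denote positive integers. We have $h_{r,-s}=h_{r,s}+rs$. The difference $h_{r,s}-h_{r',s'}$ is constant only if $(r,s)=(r',s')$.

Let $w,h',h''$ be indeterminates. For a partition $\l=(\l_1\geq\cdots\geq\l_j)$ of $N$ set $L(-\l)=L(-\l_1)\cdots L(-\l_j)$ and
$$\gamma_\l(w;h')=\prod_{i=1}^j(w+\l_ih-h'+\l_{i+1}+\cdots+\l_j).$$
These polynomials arise as follows. Let $\phi,\phi'$ be primary of weights $h,h'$, and let $\Psi_k$ be the weight $k$ coefficient of $Y(\phi,z)\phi'$. The commutator formula gives $L(n)\Psi_k=(k-n+nh-h')\Psi_{k-n}$ for $n\geq1$. Hence for every primary vector $u$ of weight $w$,
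\begin{equation}\label{ward}
(L(-\l)u,\Psi_{w+N})=\gamma_\l(w;h')\,(u,\Psi_w).
\end{equation}

Let $S_N$ be the Gram matrix of $V(c,w)$ at level $N$ in the basis given by the $L(-\l)$. By the Kac formula, $\det S_N$ is a nonzero rational multiple of $\prod_{rs\leq N}(w-h_{r,s})^{P(N-rs)}$, where $P$ is the partition function. The coefficients of the conformal block are
$$f_N(w)=\sum_{\l,\l'}\gamma_\l(w;h')\,(S_N^{-1})_{\l\l'}\,\gamma_{\l'}(w;h'').$$
Except in Proposition \ref{res}(1), Lemma \ref{inv} and the proof of Lemma \ref{fock}, we take $h'=h''=h$.

\begin{prop}\label{res}
(1) As a function of $w$, $f_N$ has at most simple poles, at the points $h_{r,s}$ with $rs\leq N$. There are elements $R_{r,s}\in K[h',h'']$, independent of $N$, such that
$$\Res_{w=h_{r,s}}f_N=R_{r,s}\,f_{N-rs}(h_{r,-s}).$$

(2) If $h'=h''=h$, then
\begin{equation}\label{R}
R_{r,s}=\pm\frac{1}{2^{4rs+1}\,t}\cdot
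\frac{\prod_{(k,l)\in I}\<k,l\>^2\big(16ht+4(t-1)^2-\<k,l\>^2\big)}{\prod_{(k,l)\in J}\<k,l\>}.
\end{equation}
Here $I=\{1-r,3-r,\dots,r-1\}\times\{1-s,3-s,\dots,s-1\}$, and $J$ consists of the integer pairs with $-r<k\leq r$ and $-s<l\leq s$, other than $(0,0)$ and $(r,s)$. In particular $R_{r,s}=0$ if $rs$ is odd.
\end{prop}

This is Zamolodchikov's residue formula, and we recall its sources. The radical of $V(c,h_{r,s})$ is the irreducible Verma module generated by a singular vector $\chi_{r,s}=(L(-1)^{rs}+\cdots)v$. Its dimension at level $N$ equals the order of vanishing of $\det S_N$. So $S_N^{-1}$ has a simple pole, whose residue is the inverse of the $w$-derivative of the form on the radical. This gives (1), with $R_{r,s}$ equal to the product of the values of $\gamma(w;h')$ and $\gamma(w;h'')$ on $\chi_{r,s}$, divided by the $w$-derivative of the norm of $\chi_{r,s}$. The values of $\gamma$ are given by the projection formula of \cite{FF} (see also \cite{K}). The derivative is $\pm2\prod_J t^{-1/2}\<k,l\>$ by the main theorem of \cite{Y}. The sign in (\ref{R}) will play no role.

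\begin{lem}\label{blocks}
Let $k\geq0$ be zero or a nonsquare. Then $f_N(k)\in K$ is regular at $t=1$. Its value there is $\gamma^TS^{-1}\gamma$, where $S$ is the Gram matrix of $L(1,k)$ at level $N$ in a monomial basis and $\gamma=(\gamma_\l(k;h))$.
\end{lem}

\pf For a nonsquare this follows from the Kac formula. For $k=0$, list first the partitions with no part equal to 1. Then
$$S_N=\begin{pmatrix}A&wB\\ wB^T&wD\end{pmatrix},\qquad \gamma=\begin{pmatrix}\gamma'\\ w\gamma''\end{pmatrix}$$
with polynomial entries. Over $K$, the determinant of $S_N$ vanishes at $w=0$ to order $P(N-1)$, which is the size of $D$. So $A(0)$ and $D(0)$ are invertible, and $f_N(0)=\gamma'(0)^TA(0)^{-1}\gamma'(0)$. At $t=1$ the matrix $A(0)$ is the Gram matrix of $L(1,0)$, by Proposition \ref{vir}. \qed

\medskip
For $k$ as in the lemma we put
$$B_k(z)=\sum_{N\geq0}f_N(k)|_{t=1}\,z^N\in\Q[[z]].$$
The order of the two substitutions matters when $k=0$. The Gram matrices of $L(1,0)$ at levels $2,3,4$ are $(\frac12)$, $(2)$ and $\left(\begin{smallmatrix}5&3\\3&9/2\end{smallmatrix}\right)$, and the corresponding vectors $\gamma$ are $(h)$, $(2h)$ and $(3h,h(h+2))$. Thus
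$$B_0=1+2h^2z^2+2h^2z^3+\tfrac1{27}h^2(10h^2+4h+49)z^4+\cdots.$$
Comparing with $F^+=\frac12\big((1-z)^{2h}+(1-z)^{-2h}\big)$ we find
\begin{equation}\label{diff}
B_0-F^+=-\tfrac1{54}h^2(4h-1)^2z^4+O(z^5).
\end{equation}

To extract the coefficients of an expansion in blocks, define $G_N(w)$ recursively by
\begin{equation}\label{G}
\sum_{i+j=N}f_i(w-N)\,G_j(w)=\delta_{N,0}\qquad(N\geq0).
\end{equation}

\begin{lem}\label{inv}
We have $G_N(w)\prod_{rs\leq N}(w-h_{r,-s})\in\Q[t^{\pm1},w,h',h'']$, and
$$\Res_{w=h_{r,-s}}G_N=-R_{r,s}\,G_{N-rs}(h_{r,s}).$$
\end{lem}

\pf We use induction on $N$ in the formula $G_N(w)=-\sum_{i\geq1}f_i(w-N)G_{N-i}(w)$. The possible poles are $h_{r,s}+N$ and $h_{r,s}+rs$ with $rs\leq N$, and points belonging to different pairs $(r,s)$ are distinct. If $N=rs$, only $f_N(w-N)$ is singular, and the residue is $-R_{r,s}$. Let $N'=N-rs>0$. By (\ref{G}), the residue at $w=h_{r,s}+N$ is
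$$-R_{r,s}\sum_{i+j=N'}f_i(h_{r,s}+rs)\,G_j(h_{r,s}+N)=0,$$
and the residue at $w=h_{r,-s}$ is
$$R_{r,s}\sum_{i\geq1}f_i(h_{r,s}-N')\,G_{N'-i}(h_{r,s})=-R_{r,s}\,G_{N'}(h_{r,s}).$$
All these poles are simple. Finally, $G_N$ is a quotient of two elements of $\Q[t^{\pm1},w,h',h'']$ with denominator monic in $w$, and division by a monic polynomial preserves this ring. \qed

\medskip
For a series $F=\sum_{k\geq0}F_kz^k$ and an integer $M\geq0$ set
$$\La_M(w)=\La_M[F](w)=\sum_{N=0}^MG_N(w)F_{M-N}.$$
Its poles in $w$ are simple and lie among the $h_{r,-s}$ with $rs\leq M$ and $rs$ even. Moreover
\begin{equation}\label{resL}
\Res_{w=h_{r,-s}}\La_M=-R_{r,s}\,\La_{M-rs}(h_{r,s}).
\end{equation}
At $t=1$ the point $h_{r,-s}$ becomes $(r+s)^2/4$. So if $M$ is a nonsquare, then $\La_M$ is regular at $(w,t)=(M,1)$.

\begin{lem}\label{fock}
If $M>0$ is a nonsquare, then $\La_M[F^+]$ vanishes at $(w,t)=(M,1)$.
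\end{lem}

\pf Let $\alpha^2=2h$. Consider the Fock module of $M(1)$ with highest weight vector $e^\epsilon$, for generic $\epsilon$, with the form for which $a(n)$ is adjoint to $a(-n)$. As a Virasoro module it is the irreducible module $V(1,\epsilon^2/2)$. Write
$$\exp\Big(\pm\alpha\sum_{n>0}a(-n)z^n/n\Big)e^\epsilon=\sum_N\psi_N^\pm z^N.$$
Up to a power of $z$ this is $Y(e^{\pm\alpha},z)e^{\epsilon\mp\alpha}$, so (\ref{ward}) holds with $h'$ replaced by $h^\pm=(\epsilon\mp\alpha)^2/2$. Hence for $t=1$ and $(h',h'')=(h^+,h^\pm)$,
$$\sum_Nf_N(\epsilon^2/2)z^N=\sum_N(\psi_N^+,\psi_N^\pm)z^N=(1-z)^{\mp2h}.$$
Insert this in (\ref{G}) with $N=M$ and $w=M+\epsilon^2/2$. By Lemma \ref{inv} we may let $\epsilon\to0$, and then $h^\pm\to h$. \qed

\section{Valuations and the coefficients of square weight}

The aim of this section is the following theorem.

\begin{theorem}\label{series}
Let $F\in\C[[z]]$ be a series whose coefficients generate a finitely generated abelian group. Then $F$ has no expansion
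\begin{equation}\label{exp}
F=C_0B_0(z)+\sum_{k>0\ {\rm nonsquare}}C_kz^kB_k(z)\qquad\text{with }C_0\neq0.
\end{equation}
\end{theorem}

Suppose such an expansion exists, and apply to it a $\Q$-linear map $\C\to\Q$ which sends $C_0$ to 1. We may then assume that $C_0=1$, that all $C_k$ are rational, and that $F$ has bounded denominators. All series below have rational coefficients with bounded denominators.

We use two valuations on $K$. The first is $\ord$, the order of vanishing at $t=1$. The second depends on an odd prime $p$. Put
$$t=1+p\beta,\qquad v\Big(\sum a_i\beta^i\Big)=\min_iv_p(a_i).$$
The residue field of $v$ is $\F_p(\beta)$. We always assume that {\em $h$ is a quadratic nonresidue modulo $p$, and that $p$ divides no denominator of the series under discussion}. We extend either valuation $\nu$ to $K(w)$ by $\nu(\sum a_iw^i)=\min\nu(a_i)$.

\begin{lem}\label{gauss}
We have $\ord(\La_M)\geq0$ and $v(\La_M)\geq-v_p(M!)$. In particular $v(\La_M)\geq-M/p$ if $M<p^2$.
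\end{lem}

\pf The first claim follows from Lemma \ref{inv}. For the second, it suffices by (\ref{G}) to show that the entries of $S_N^{-1}$ satisfy $v\geq-v_p(N!)$.

Extend $v$ to a field containing elements $\kappa,\mu$ with $\kappa^2=(t-1)^2/2t$ and $\mu^2=2w+\kappa^2$. Both are integral, and the residue of $\mu$ is transcendental over the residue field of $K(\kappa)$. On the Fock space with $a(0)=\mu$, the operators
$$L^\kappa(n)=\tfrac12\sum_k:\!a(k)a(n-k)\!:+\,n\kappa a(n)-\tfrac12\kappa^2\delta_{n,0}$$
define a Virasoro action with central charge $c$ and highest weight $w$. The adjoint of $L^\kappa(n)$ is $L^{-\kappa}(-n)$. Let $X_\kappa$ be the matrix expressing the vectors $L^\kappa(-\l)1$ of level $N$ in the monomials $a(-\l)1$. Then $S_N=X_{-\kappa}^TZX_\kappa$, where $Z$ is diagonal. The entries of $Z$ are the orders of centralizers in the symmetric group on $N$ letters, so they divide $N!$.

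The entries of $X_\kappa$ lie in $\Z[\frac12,\kappa,\mu]$. If $\l$ has $j$ parts, then $L^\kappa(-\l)1$ equals $\mu^ja(-\l)1$ plus terms of lower degree in $\mu$. So $\det X_{\pm\kappa}$ is monic in $\mu$, and is therefore a unit. \qed

\medskip
The next lemma is a simple case of the non-archimedean Mittag-Leffler theorem.

\begin{lem}\label{ML}
Let $\nu$ be $\ord$ or $v$, with valuation ring $O\subset K$. Let $g\in K(w)$ have only simple poles $y_i\in O$, with residues $g_i$. If $x\in O$ is not a pole, then
$$\nu\Big(g(x)-\sum_{\nu(x-y_i)>0}\frac{g_i}{x-y_i}\Big)\geq\nu(g).$$
\end{lem}

\pf Write $g=Q/D_1D_2$, where $D_1$ is the product of the $w-y_i$ with $\nu(x-y_i)>0$ and $D_2$ is the product of the others. Scaling $g$, we may assume that $\nu(g)=0$, so $Q\in O[w]$. The resultant of the monic polynomials $D_1,D_2$ is a unit. Hence $g=Q_1/D_1+Q_2/D_2$ with $Q_1,Q_2\in O[w]$ and $\deg Q_1<\deg D_1$. The expression to be estimated is $Q_2(x)/D_2(x)$, and $D_2(x)$ is a unit. \qed

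\medskip
Let $\La_M^*(x)$ denote the expression estimated in Lemma \ref{ML} when $g=\La_M$. We now iterate, using (\ref{resL}). Fix an integer $n\geq1$ and put $x_0=M_0=n^2$ and $b_0=2n$. For a sequence $(r_1,s_1),\dots,(r_q,s_q)$ with $q\geq0$, put
$$a_i=r_i+s_i,\qquad b_i=|r_i-s_i|,\qquad x_i=h_{r_i,s_i},\qquad M_i=M_{i-1}-r_is_i.$$
Call the sequence a {\em path} if, for each $i$, the product $r_is_i$ is even, $M_i\geq0$, and $\nu(x_{i-1}-h_{r_i,-s_i})>0$. The last condition says that $a_i=b_{i-1}$ if $\nu=\ord$, and that $a_i\equiv\pm b_{i-1}\pmod p$ if $\nu=v$. Then
\begin{equation}\label{path}
\La_{n^2}(n^2)=\sum_{\rm paths}\La^*_{M_q}(x_q)\prod_{i=1}^q\frac{-R_{r_i,s_i}}{x_{i-1}-h_{r_i,-s_i}}.
\end{equation}
The denominators are computed from the following identities, in which $x$ is an integer and $a=r+s$:
\begin{align}
4t(x-h_{r,-s})&=(4x-a^2)+(4x-2ra)(t-1)+(1-r^2)(t-1)^2,\label{den1}\\
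4t(h_{r,s}-h_{r',-s'})&=\<r-r',s+s'\>\,\<r+r',s-s'\>.\label{den2}
\end{align}

For an integer $a\geq0$, let $o(a)$ be the odd integer in $[1,p]$ congruent to $\pm a$ modulo $p$, and let $e(a)=p-o(a)$. Thus $o(a)$ is the distance from $a$ to the multiples of $p$ of the opposite parity, and $e(a)$ is the distance to those of the same parity. Put
$$\rho(y)=y-\frac{y^2}{2p},$$
an increasing function on $[0,p]$. We write $[\,\cdot\,]$ for 1 or 0 according as the enclosed statement is true or false.

\begin{lem}\label{valR}
Let $rs$ be even, $a=r+s$ and $b=|r-s|$.

(1) If $a$ is even, then $\ord(R_{r,s})=1+[b=0]$.

(2) If $a\leq p^2$ and $\min(r,s)<p$, then
$$v(R_{r,s})=1+[p\mid b]-\frac{2rs}{p}-\rho(o(a))+\rho(o(b)).$$

(3) If $a$ is odd and $a<p$, then $(p\beta)^{a-b-1}R_{r,s}$ is a unit whose residue lies in $\F_p^\times$.
\end{lem}

\pf The factor $16ht+4(t-1)^2-\<k,l\>^2$ in (\ref{R}) has residue $16h-(k-l)^2$. This is nonzero for both valuations, by the assumptions on $h$ and $p$. Put
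$$m(d)=(a-|d|)_+-(b-|d|)_+.$$
The number of $(k,l)\in J$ with $k-l=d$ is $m(d)-[d=0]-[d=r-s]$. The number of such pairs in $I$ is $m(d)/2$ if $d\equiv a\pmod2$, and is zero otherwise. Taking $d=0$ gives (1). It also gives (3), since then every $\<k,l\>$ with $k\neq l$ has residue $k-l\in\F_p^\times$.

In case (2), $\<k,l\>=(k-l)+kp\beta$ has valuation $[p\mid k-l]$ for all the pairs that occur. Therefore
$$v(R_{r,s})=1+[p\mid b]-\sum_{d\in\Gamma}m(d),$$
where $\Gamma$ is the set of multiples of $p$ with parity opposite to that of $a$ and $b$. For real $y\geq0$, the functions
$$\sum_{d\in\Gamma}(y-|d|)_+\qquad\text{and}\qquad\frac{y^2}{2p}+\rho({\rm dist}(y,\Gamma))$$
are continuous and have the same slope on each interval $(ip,(i+1)p)$. So they differ by a constant. Since $a^2-b^2=4rs$, this proves (2). \qed

\begin{lem}\label{coef}
For every integer $M\geq1$ and every series $F$, the element $\La_M[F](M)$ of $K$ is regular at $t=1$. Denote its value there by $c_M(F)$. If $F$ has the form (\ref{exp}), then $c_M(F)=C_M$ when $M$ is a nonsquare, and $c_M(F)=0$ when $M$ is a square.
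\end{lem}

\pf Regularity has to be checked only for $M=n^2$. Use (\ref{path}) with $\nu=\ord$. All the $a_i$ are even. By (\ref{den1}) the first denominator has order $1+[b_1=0]$; note that $r_1=s_1=n$ forces $n\geq2$. In each later denominator exactly one factor of (\ref{den2}) vanishes at $t=1$, and it equals $k(t-1)$ with $k>0$. By Lemmas \ref{gauss}, \ref{ML} and \ref{valR}(1), every term of (\ref{path}) has order at least 0.

In particular each $G_N(M)$ with $N\leq M$ is regular at $t=1$. For $k\leq M$ equal to zero or a nonsquare, (\ref{G}) gives
$$\sum_{i+j=M-k}f_i(k)G_j(M)=\delta_{k,M}.$$
Setting $t=1$ we obtain $c_M(z^kB_k)=\delta_{k,M}$. This also holds trivially for $k>M$. \qed

\medskip
Call an element of $K$ {\em tame} if it can be written $A(\beta)/B(\beta)$ with $A\in\Q[\beta]$, $B\in\Z[\beta]$ and $p\nmid B(0)$. The tame elements form a ring containing $\Q[t^{\pm1}]$. By (\ref{den1}), the element $(x-h_{r,-s})^{-1}$ is tame if $p^2\nmid4x-(r+s)^2$.

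\begin{lem}\label{end}
Let $\La\in K$ be tame and let $j\geq1$. Suppose that $v(p^{2j}\La)\geq0$ and that the residue of $p^{2j}\La$ is
$$\beta^{1-2j}\sum_{i=1}^{2j}\frac{g_i}{1+\kappa_i\beta},$$
where the $\kappa_i\in\F_p^\times$ are distinct and the $g_i\in\F_p$ are not all zero. Then $\La|_{t=1}\neq0$.
\end{lem}

\pf Write $p^{2j}\La=A/B$ as in the definition. Then $A$ has $p$-integral coefficients. So the residue is regular at $\beta=0$, with value $A(0)/B(0)$ modulo $p$. On the other hand, the product of the residue with $\prod_i(1+\kappa_i\beta)$ is $\beta^{1-2j}$ times a nonzero polynomial of degree at most $2j-1$. Being regular at 0, this product is a nonzero constant. Hence $A(0)\neq0$. \qed

\medskip
We first show that the vacuum block forces other blocks to occur.

\begin{prop}\label{first}
Let $F$ have the form (\ref{exp}) with $C_0=1$. Then $C_{p+1}\neq0$ for every sufficiently large prime $p$ modulo which $h$ is a nonresidue.
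\end{prop}

\pf For $p>3$ the integer $p+1$ is a nonsquare. Put $E=F-F^+$. By Lemmas \ref{fock} and \ref{coef}, $C_{p+1}$ is the value at $t=1$ of $\La=\La_{p+1}[E](p+1)$.

Since $E_0=0$, the function $\La_4[E]$ involves only $G_0,\dots,G_3$, so it is regular at $(w,t)=(4,1)$. By (\ref{G}), the terms $C_2z^2B_2$ and $C_3z^3B_3$ of $E$ contribute nothing to its value $\eta$ at this point. Thus (\ref{diff}) gives
$$\eta=-\tfrac1{54}h^2(4h-1)^2\neq0.$$

Again because $E_0=0$, the poles of $\La_{p+1}[E]$ come from pairs with $rs\leq p$ and $rs$ even. For large $p$, the only such pairs with $p\mid4(p+1)-(r+s)^2$ are $(p-3,1)$ and $(1,p-3)$. For these two, $4(p+1)-(r+s)^2=p(8-p)$. Hence $\La$ is tame. By Lemmas \ref{gauss} and \ref{ML},
$$\La=-\sum_{\{r,s\}=\{p-3,1\}}\frac{R_{r,s}\,\La_4[E](h_{r,s})}{p+1-h_{r,-s}}+\La^*,\qquad v(\La^*)\geq-1.$$
In both terms $h_{r,s}$ has residue 4. So for large $p$, the element $\La_4[E](h_{r,s})$ is a unit with residue $\eta$. By (\ref{den1}), the two denominators divided by $p$ have residues $2(1-\beta)$ and $2(1+\beta)$. By Lemma \ref{valR}(3), $p^2\La$ has residue
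$$\beta^{-1}\Big(\frac{g_1}{1-\beta}+\frac{g_2}{1+\beta}\Big),\qquad g_1,g_2\in\F_p^\times.$$
Now apply Lemma \ref{end}. \qed

\medskip
The main step is the passage from a nonsquare weight to a square weight.

\begin{prop}\label{second}
Let $F\in\Q[[z]]$ have bounded denominators. Let $m$ be a positive integer such that $m$ and $hm$ are nonsquares. If $c_m(F)\neq0$, then $c_{n^2}(F)\neq0$ for infinitely many $n$.
\end{prop}

\pf {\em Step 1: the choice of $p$ and $n$.} By quadratic reciprocity and Dirichlet's theorem, there are arbitrarily large primes $p$ modulo which $m$ is a nonzero square and $h$ is a nonresidue. Take such a prime with $p>(m+1)^2$. We also take $p$ so large that $c_m(F)$ is a $p$-adic unit, and that $F$ and the polynomial $\La_m(w)\prod_{rs\leq m}(w-h_{r,-s})$ have $p$-integral coefficients.

Let $\ell_0$ be the odd integer with $0<\ell_0<p$ and $\ell_0^2\equiv4m\pmod p$. Both $\ell_0^2-4m$ and $(p-\ell_0)^2-4m$ are nonzero multiples of $p$, because $m$ is a nonsquare. They are positive, because $p>4m$. Hence
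\begin{equation}\label{big}
\min(\ell_0,\,p-\ell_0)>\sqrt p>m+1.
\end{equation}
Write $\ell_0^2-4m=pu$. Then $0<u<(\sqrt p-1)^2$ and $u\equiv p\pmod4$. Define
$$n=\frac{p-u}4,\qquad\ell=p-2n.$$
We have $(2\sqrt p-1)/4<n<p/4$. So $n$ tends to infinity with $p$, and we may assume that $n^2>m$. Also
\begin{equation}\label{chain}
\ell^2-4n^2=pu=\ell_0^2-4m.
\end{equation}
Thus $\ell=\ell_0+2j$ for an integer $j\geq1$. We will apply Lemma \ref{end} to $\La=\La_{n^2}(n^2)$.

We check that $\La$ is tame. Let $rs\leq n^2$ and $a=r+s$. If $a\neq2n$, then $p^2\nmid4n^2-a^2$, since $p\nmid 4n$ and $a+2n<p^2$. If $a=2n$, then (\ref{den1}) reads
\begin{equation}\label{den3}
4t(n^2-h_{r,-s})=p\beta\big(4n(n-r)+(1-r^2)p\beta\big).
\end{equation}
Here $p\nmid4n(n-r)$ if $r\neq n$, and $p\nmid1-r^2$ if $r=n$. By Lemma \ref{inv}, $\La$ is therefore a tame element divided by a power of $\beta$. It is regular at $\beta=0$ by Lemma \ref{coef}, so it is tame.

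\smallskip
{\em Step 2: two inequalities along a path.} We use (\ref{path}) with $\nu=v$. Let $\Gamma$ be $2p\Z$ or $p+2p\Z$. For $y\geq0$,
$$y^2-{\rm dist}(y,\Gamma)^2=\max_{0\leq d\in\Gamma}d(2y-d).$$
This function is strictly increasing, except that it vanishes on $[0,p]$ when $\Gamma=2p\Z$. Since $b_i<a_i$ and they have the same parity, it follows that
$$\delta_i:=a_i^2-b_i^2-o(a_i)^2+o(b_i)^2\geq0,$$
with equality only if $a_i$ is odd and $a_i\leq p$. The same inequality holds with $e$ in place of $o$. Note also that $p\mid\delta_i$.

We have $o(a_i)=o(b_{i-1})$, $e(a_i)=e(b_{i-1})$ and $a_i^2-b_i^2=4(M_{i-1}-M_i)$. At the start, $o(b_0)=\ell$ and $e(b_0)=2n$. Summing, we obtain for $0\leq i\leq q$
\begin{equation}\label{mono}
o(b_i)^2-4M_i=\ell_0^2-4m+\delta_1+\cdots+\delta_i>0,\qquad e(b_i)^2-4M_i\geq0.
\end{equation}
In particular, if $\theta_i$ is the distance from $b_i$ to $p\Z$, then
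\begin{equation}\label{level}
4M_i\leq\theta_i^2.
\end{equation}

\smallskip
{\em Step 3: the denominators.} We claim that
\begin{equation}\label{claim}
v(x_{i-1}-h_{r_i,-s_i})\leq1+[p\mid b_i].
\end{equation}
For $i=1$ this follows from (\ref{den1}) and (\ref{den3}), as in Step 1. Let $i\geq2$, and write $(r,s)=(r_{i-1},s_{i-1})$ and $(r',s')=(r_i,s_i)$. Since $M_{i-1}>0$, (\ref{level}) shows that $p\nmid b_{i-1}$, and so $p\nmid a_i$. The two factors in (\ref{den2}) have residues $r-s\mp a_i$. Hence exactly one of them, say $\<k,l\>$, is not a unit.

We have $|k-l|\leq b_{i-1}+a_i<p^2$. So $v(\<k,l\>)=1$ unless $k=l$ and $p\mid k$. Suppose that this happens. Then $k=r-r'=s+s'$ or $k=r+r'=s-s'$. In either case $k\geq p$ and
$$rs+r's'=k(a_{i-1}-k).$$
The integer $a_{i-1}-k$ is therefore positive. It is congruent to $\pm b_{i-2}$ modulo $p$, so it is at least $\theta_{i-2}$. By (\ref{level}),
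$$p\,\theta_{i-2}\leq rs+r's'\leq M_{i-2}\leq\theta_{i-2}^2/4.$$
This is impossible, because $0<\theta_{i-2}<p$. So the valuation in (\ref{claim}) equals 1 for $i\geq2$.

\smallskip
{\em Step 4: the dominant paths.} Lemma \ref{valR}(2) applies to every step, since $r_is_i\leq n^2$. By (\ref{claim}), the $i$-th factor in (\ref{path}) has valuation at least
$$-\frac{2r_is_i}p-\rho(o(b_{i-1}))+\rho(o(b_i)).$$
Also $v(\La^*_{M_q}(x_q))\geq-M_q/p$ by Lemmas \ref{gauss} and \ref{ML}. Adding these bounds and using (\ref{chain}), we see that the term of the path has valuation at least
\begin{equation}\label{bound}
-\frac{2n^2}p-\rho(\ell)+\rho(o(b_q))=-2j+\rho(o(b_q))-\rho(\ell_0)-\frac{2m}p.
\end{equation}
By (\ref{mono}) and (\ref{big}), $o(b_q)^2\geq\ell_0^2-4m>(\ell_0-2)^2$. Thus $o(b_q)\geq\ell_0$. If $o(b_q)\geq\ell_0+2$, then (\ref{bound}) is greater than $-2j$, because
$$\rho(\ell_0+2)-\rho(\ell_0)=\frac{2(p-\ell_0-1)}p>\frac{2m}p.$$
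Such paths do not contribute to the residue of $p^{2j}\La$.

Suppose that $o(b_q)=\ell_0$. Then $\delta_1+\cdots+\delta_q=4(m-M_q)$ is a nonnegative multiple of $p$ which is at most $4m<p$. So $M_q=m$ and all the $\delta_i$ vanish. Hence every $a_i$ is odd and at most $p$, and
\begin{equation}\label{dom}
\ell=a_1>b_1=a_2>b_2=\cdots=a_q>b_q=\ell_0.
\end{equation}

\smallskip
{\em Step 5: the residue.} Consider a path satisfying (\ref{dom}). The poles $h_{r,-s}$ of $\La_m$ have $r+s\leq m+1$. By (\ref{big}), none of them has the same residue as $x_q$, whose residue is $m$. Therefore $\La_m^*(x_q)=\La_m(x_q)$. This is a unit with residue $c_m(F)$, by the choice of $p$.

For $i\geq2$, (\ref{den2}) and Step 3 show that the $i$-th denominator is $p\beta$ times a unit with residue in $\F_p^\times$. By (\ref{den1}) and (\ref{chain}), the first denominator divided by $p$ has residue
$$-\tfrac14(u+\ell d\beta),\qquad d=r_1-s_1.$$
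Now use Lemma \ref{valR}(3) and the equality $\sum_i(a_i-b_i)=2j$. They show that $p^{2j}$ times the term of the path has residue
$$\frac{g\,\beta^{1-2j}}{1+u^{-1}\ell d\beta}\qquad\text{with }g\in\F_p^\times.$$

The possible values of $d$ are $\pm\ell_0,\pm(\ell_0+2),\dots,\pm(\ell-2)$. These $2j$ odd integers lie between $-p$ and $p$, so they are distinct and nonzero modulo $p$. There is exactly one path (\ref{dom}) with $d=\ell_0$, namely the path with the single step $(\ell_0+j,j)$. Its contribution cannot be cancelled by another path. So Lemma \ref{end} applies and gives $c_{n^2}(F)\neq0$. \qed

\medskip
We can now complete the proof of Theorem \ref{series}. The primes modulo which $h$ is a nonresidue have positive density among all primes, whereas $h(p+1)$ is a square for only $O(\sqrt X)$ integers $p\leq X$. By Proposition \ref{first} we can therefore find $m=p+1$ such that $m$ and $hm$ are nonsquares and $c_m(F)=C_m\neq0$. Proposition \ref{second} gives $n\geq1$ with $c_{n^2}(F)\neq0$. This contradicts Lemma \ref{coef}. \qed

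\section{Classification of vertex operator algebras with $c=1$}

Our main theorem is the following.

\begin{theorem}\label{mt}
A simple vertex operator algebra with $c=1$ is a sum of highest weight modules for the Virasoro algebra if and only if it is isomorphic to a member of (\ref{list}).
\end{theorem}

We begin by relating four-point functions to the series of Section 4. Let $V$ have $c=1$ and a non-degenerate invariant form with $(\1,\1)=1$. Let $\phi$ be a primary vector of weight $h\in\Z$. Write
$$Y(\phi,z)\phi=\sum_k\Psi_kz^{k-2h}\quad(\Psi_k\in V_k),\qquad F_\phi(z)=\sum_k(\Psi_k,\Psi_k)z^k.$$
The invariance of the form gives
\begin{equation}\label{four}
(\phi,Y(\phi,x)Y(\phi,y)\phi)=(-1)^hy^{-2h}F_\phi(y/x),\qquad(\1,\Psi_0)=(-1)^h(\phi,\phi).
\end{equation}

\begin{lem}\label{decomp}
Suppose that $V$ is completely reducible for the Virasoro algebra, and that its primary vectors of weight 0 are the multiples of $\1$. Then
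$$F_\phi=\sum_kC_kz^k\widetilde B_k(z),\qquad C_0=(\phi,\phi)^2,$$
where $k$ runs over the weights of the nonzero primary vectors and $\widetilde B_k\in1+z\C[[z]]$. If $h$ is a positive nonsquare and $k\geq0$ is zero or a nonsquare, we may take $\widetilde B_k=B_k$.
\end{lem}

\pf Let $P_k$ be the space of primary vectors of weight $k$. Then $V$ is the orthogonal direct sum of the modules $P_k\otimes L(1,k)$. Let $u_k$ be the component of $\Psi_k$ in $P_k$. Let $\psi_N$ be the vector of level $N$ in $L(1,k)$ whose pairings with a monomial basis are the numbers $\gamma_\l(k;h)$. By (\ref{ward}), the component of $\Psi_{k+N}$ in $P_k\otimes L(1,k)$ is $u_k\otimes\psi_N$. Put $C_k=(u_k,u_k)$ and $\widetilde B_k=\sum_N(\psi_N,\psi_N)z^N$. The value of $C_0$ comes from (\ref{four}), and the last assertion is Lemma \ref{blocks}. \qed

\medskip
The next theorem is the spectrum condition. It makes no assumption on the structure of $V$ as a Virasoro module.

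\begin{theorem}\label{spec}
Let $V$ be a simple self-dual vertex operator algebra of CFT type with $c=1$. If $V\neq L(1,0)$, then $V$ contains a nonzero primary vector of weight $n^2$ for some integer $n\geq1$.
\end{theorem}

\pf Assume that there is no such vector. The Virasoro submodule generated by $\1$ is $L(1,0)$, and the form is non-degenerate on it. Let $U$ be any completely reducible submodule containing $\1$ on which the form is non-degenerate, so that $V=U\oplus U^\perp$. If $U^\perp\neq0$, its lowest weight space consists of primary vectors, and its weight is a positive nonsquare. By Proposition \ref{vir} this space generates a direct sum of irreducible Verma modules, on which the form is again non-degenerate. By induction on the weight, $V$ is the orthogonal direct sum of $L(1,0)$ and modules $L(1,k)$ with $k$ a positive nonsquare.

Since $V\neq L(1,0)$, there is a primary vector $\phi$ of positive nonsquare weight $h$ with $(\phi,\phi)\neq0$. By Lemma \ref{decomp}, $F_\phi$ has an expansion (\ref{exp}). By locality and (\ref{four}), $(1-z)^{2h}F_\phi(z)$ is a polynomial. So the coefficients of $F_\phi$ generate a finitely generated abelian group. This contradicts Theorem \ref{series}. \qed

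\medskip
It remains to see that the hypotheses of Theorem \ref{spec} hold in the setting of Theorem \ref{mt}.

\begin{lem}\label{auto}
Let $V$ be a simple vertex operator algebra with $c=1$ which is a sum of highest weight modules for the Virasoro algebra. Then $V$ is self-dual, of CFT type, and completely reducible for the Virasoro algebra.
\end{lem}

\pf Let $V'$ be the sum of the highest weight submodules with square highest weight, and let $V''$ be the sum of the others. By Proposition \ref{vir}, $V=V'\oplus V''$, and clearly $\1\in V'$. The space $V'_1$ is spanned by primary vectors and by vectors $L(-1)u$ with $u$ primary of weight 0. Hence $L(1)V_1'=0$, and $\1\notin L(1)V_1$. So $V$ has an invariant form with $(\1,\1)=1$. It is non-degenerate because $V$ is simple.

For complete reducibility we repeat the argument of \cite[Lemma 5.9]{DJ1}. A reducible highest weight submodule would contain a nonzero primary vector in $\sum_{n>0}L(-n)V$. Such a vector is orthogonal to all primary vectors and to $\sum_{n>0}L(-n)V$. These span $V$, a contradiction.

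Consequently every primary vector of weight 0 is killed by $L(-1)$. Since $V$ is simple, it is a multiple of $\1$. Thus $V$ is of CFT type provided that its lowest weight $h$ is not negative.

Suppose that $h<0$, and choose $\phi\in V_h$ with $(\phi,\phi)\neq0$. The series $Y(\phi,z)\phi$ is divisible by $z^{|h|}$. By commutativity and associativity, $(\phi,Y(\phi,x)Y(\phi,y)\phi)$ is then a polynomial divisible by $(xy(x-y))^{|h|}$. It is homogeneous of degree $2|h|$, so it vanishes, and $F_\phi=0$. But $C_0\neq0$ in Lemma \ref{decomp}, and the least $k$ with $C_k\neq0$ gives a nonzero coefficient of $F_\phi$. This is a contradiction. \qed

\medskip
We now prove Theorem \ref{mt}. The members of (\ref{list}) are unitary, hence completely reducible for the Virasoro algebra. Conversely, let $V$ be simple with $c=1$ and a sum of highest weight modules. By Lemma \ref{auto} and Theorem \ref{spec}, either $V=L(1,0)$ or $V$ contains $L(1,n^2)$ for some $n\geq1$. Theorem \ref{cgg} now applies. \qed

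\begin{coro}\label{ising}
Let $V$ be a simple vertex operator algebra with $c=1$ which is a sum of highest weight modules for the Virasoro algebra. If $V_1=0$ and $\dim V_2\geq2$, then $V\cong L(\frac12,0)\otimes L(\frac12,0)$.
\end{coro}

\pf The algebras $M(1)$, $V_{L_{2n}}$ and $V_{L_2}^+$ have nonzero weight one space. The algebras $L(1,0)$, $M(1)^+$ and $V_{L_{2n}}^+$ with $n\geq3$ have one-dimensional weight two space. So do the three exceptional orbifolds, since they have zero weight one space and are sums of modules $L(1,k^2)$ \cite{DG}. This leaves $V_{L_4}^+$, which is isomorphic to $L(\frac12,0)\otimes L(\frac12,0)$ by \cite{DMZ}. \qed

\begin{coro}\label{nets}
Every irreducible, diffeomorphism covariant conformal net on $S^1$ with $c=1$ satisfies the spectrum condition. It is therefore isomorphic to the net associated with a member of (\ref{list}).
\end{coro}

\pf By \cite{HT2}, the eigenspaces of $L(0)$ on the vacuum Hilbert space are finite dimensional. By \cite{HT1}, their direct sum is a unitary vertex operator algebra whose Virasoro action is that of the net. Its weight zero space is one-dimensional, so it is simple, self-dual and of CFT type. Theorem \ref{spec} gives the first assertion. The second is then the classification in \cite{XF}. \qed

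\begin{remark}
The hypothesis on highest weight modules cannot be removed from Corollary \ref{ising}. For irrational $c_1$, the algebra $L(c_1,0)\otimes L(1-c_1,0)$ satisfies all the other hypotheses but not the conclusion. For strongly rational algebras with $\tilde c=1$ this hypothesis is unnecessary by \cite{XS2}, a result which Theorem \ref{mt} does not contain. The proofs of Theorems \ref{series} and \ref{spec} are independent of the recent preprints cited here. Those enter only through Theorem \ref{cgg} and Corollary \ref{nets}.
\end{remark}

\end{document}
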